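\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem*{Conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\begin{document}

\title{\textbf{\Large Anderson localization at all energies\\
in randomly twisted tubes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an arbitrarily weak random twist of a three-dimensional
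tube of non-circular cross-section makes the entire spectrum of the
Dirichlet Laplacian pure point, with exponentially decaying
eigenfunctions. The same method gives localization at all energies
for Anderson models on continuum strips. The proof combines a local
Wegner estimate, obtained by stretching the tube, with the construction
of a weak periodic twist that opens a spectral gap at any prescribed
energy other than a transverse eigenvalue.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

Ekholm, Kova\v{r}\'{\i}k and Krej\v{c}i\v{r}\'{\i}k~\cite{EKK}
discovered that a quantum particle in a tube of non-circular
cross-section feels a twist as a repulsion: the Dirichlet Laplacian
acquires a Hardy inequality at the bottom of its spectrum.
Krej\v{c}i\v{r}\'{\i}k and Zuazua~\cite{KZ} deduced a faster decay of
the heat semigroup, and Grillo, Kova\v{r}\'{\i}k and
Pinchover~\cite{GKP} found sharp bounds on the heat kernel.
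These results concern one local twist and the lowest energies.
Their common message is that twisting works against trapping.

Among the problems raised at the end of~\cite{KZ} are twists that
persist at infinity and the effect of twisting on other evolution
equations. The two meet in a basic question about waveguides:
does a long tube with small accidental twists all along it still
conduct? We show that it does not, at any energy and however small
the twists are.

Randomly twisted tubes were studied by Kirsch, Krej\v{c}i\v{r}\'{\i}k
and Raikov~\cite{KKR}, who obtained Lifshits tails for the density of
states. For waveguides with a random boundary, localization was proved
near the bottom of the spectrum in~\cite{KS}; see~\cite{BV} for
low-energy estimates under random bending. Localization at \emph{all}
energies is known on the line~\cite{GMP,DSS} and on lattice
strips~\cite{KLS}, where the transfer matrices have finite size.
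A tube has infinitely many coupled transverse modes, and the Cauchy
problem along its axis is ill-posed. For this reason localization at
all energies is stated as an open problem in~\cite{BS} even for a random
potential in $\Real\times(0,1)$; see also the review~\cite{Bou}.
Our second objective is to solve that problem for a natural class of
potentials.

\subsection{The main results}

Let $\omega\subset\Real^2$ be bounded, open and connected.
Let $E_1<E_2<\dots$ be the distinct eigenvalues of its Dirichlet
Laplacian. We call them \emph{thresholds} and denote their set
by~$\mathcal{T}$.

The tube is assembled from cells indexed by $n\in\Int$.
The $n$-th cell has length~$\ell_n$, and along it the cross-section
turns by an angle~$\alpha_n$. More precisely, fix a bounded measurable
profile $w\geq0$ on $(0,1)$ with $\int w=1$. Set $z_0:=0$,
$z_{n+1}:=z_n+\ell_n$, and define~$\theta$ by $\theta(0)=0$ and
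$$
  \dot\theta(x_1):=\frac{\alpha_n}{\ell_n}\,
  w\Big(\frac{x_1-z_n}{\ell_n}\Big),
  \qquad z_n<x_1<z_{n+1}.
$$
For $w=1$ the cells are helical segments, while
$w\in C_0^\infty(0,1)$ gives a smooth~$\theta$.
The tube~$\Omega_\theta$ is the image of $\Omega_0:=\Real\times\omega$
under
$$
  \mathcal{L}_\theta(x):=\big(x_1,\
  x_2\cos\theta(x_1)+x_3\sin\theta(x_1),\
  -x_2\sin\theta(x_1)+x_3\cos\theta(x_1)\big).
$$
Let~$H$ be the Dirichlet Laplacian in $L^2(\Omega_\theta)$, and
let~$\chi_n$ be the characteristic function of the $n$-th cell.
We make two hypotheses.
\begin{itemize}
\item[(H1)]
Near some point of~$\partial\omega$, the set~$\omega$ is one side of a
smooth arc which is not contained in a circle centred at the origin.
\item[(H2)]
All the variables $\ell_n,\alpha_n$ are independent.
The~$\ell_n$ have a common density of bounded variation with compact
support in $(0,\infty)$. The~$\alpha_n$ have a common law whose
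support is compact and contains a neighbourhood of zero.
\end{itemize}
Every polygon satisfies (H1), and so does every smooth domain other
than a disc or an annulus centred at the origin. In (H2) one may take
the uniform distributions on $[1,1+\eps]$ and $[-\eps,\eps]$, with any
$\eps>0$.

\begin{Theorem}\label{Thm.main}
Assume \textup{(H1)} and \textup{(H2)}.
\begin{enumerate}
\item
Almost surely, the spectrum of~$H$ equals $[E_1,\infty)$ and is pure
point, and for every eigenfunction~$\Psi$ the norms $\|\chi_n\Psi\|$
decay exponentially as $|n|\to\infty$.
\item
For every compact interval $I\subset\Real\setminus\mathcal{T}$
there are $\gamma,C>0$ such that, for all $n,m\in\Int$,
\begin{equation}\label{dynamical}
  \Prob\Big(\sup_{t\in\Real}
  \big\|\chi_n e^{-itH}\one_I(H)\chi_m\big\|>e^{-\gamma|n-m|}\Big)
  \leq C\,e^{-|n-m|^{1/3}}.
\end{equation}
\end{enumerate}
\end{Theorem}

The straight tube has the same spectrum, but there it is purely
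absolutely continuous. We are not aware of an earlier proof of
localization by random twisting in any range of energies.

The second theorem concerns straight tubes in any dimension $d\geq2$.
We write $x=(x_1,x')$.

\begin{Theorem}\label{Thm.Anderson}
Let $\omega\subset\Real^{d-1}$ be bounded, open and connected.
Let $u\geq0$ be a bounded function which vanishes outside
$(0,1)\times\omega$ and is positive on a non-empty open set.
Let~$\alpha_n$ be independent, with a common density of bounded
variation whose support is compact and contains $[0,\eps_0]$ for some
$\eps_0>0$. Then, almost surely, the operator
$$
  -\Delta+\sum_{n\in\Int}\alpha_n\,u(x_1-n,x')
  \qquad\mbox{in}\qquad L^2(\Real\times\omega),
$$
with Dirichlet conditions, has pure point spectrum, and all its
eigenfunctions decay exponentially.
\end{Theorem}

\subsection{The idea of the proof}

We make no use of Lyapunov exponents. There are four steps.

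\smallskip\noindent\textbf{I.}
The eigenvalues of a bounded piece of the tube need not be monotone in
any single parameter. Away from the thresholds, however, they decrease
when the cells are stretched simultaneously with slowly decaying
weights. This gives a Wegner estimate for the spectral mass in one
cell, which is linear in the energy window up to logarithms.
The use of a vector field in the space of parameters is due to
Klopp~\cite{Klopp} (see also~\cite{HK}), and combinations of
sign-indefinite perturbations were exploited by Veseli\'c~\cite{Ves}.
Our bound on the spectral shift follows the idea of~\cite{HKNSV}.

\smallskip\noindent\textbf{II.}
For every $E\notin\mathcal{T}$ we construct an arbitrarily weak periodic
twist for which~$E$ lies in a spectral gap. The mechanism is that a
twist reflects each propagating mode into itself at second order.
To isolate these reflections we use a convexity technique from control
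theory~\cite{JK}.

\smallskip\noindent\textbf{III.}
With high probability, $L$~random cells contain a stretch of $c\log L$
cells that imitates the periodic twist. This stretch damps the resolvent
by a power of~$L$. The power may be tiny. But Step~I remains valid after
conditioning on the stretch, so that resonances cost only a power
of~$\log L$. Since cutting a tube creates a boundary of bounded size,
this small gain is enough to start an induction, which ends in
exponential decay. We measure the resolvent by fractional moments,
in the spirit of~\cite{AM,ASFH}.

\smallskip\noindent\textbf{IV.}
We pass from a fixed energy to all energies by a variant of an argument
in~\cite{ETV}, and conclude along the lines of~\cite{vDK,GK}.

\subsection{The content of the paper}

Section~\ref{Sec.Pre} collects elementary facts about twisted tubes.
Steps~I and~II occupy Sections~\ref{Sec.Wegner} and~\ref{Sec.gap},
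which are independent of each other. The main theorems are proved in
Section~\ref{Sec.loc}. Section~\ref{Sec.end} lists open problems.

\section{Preliminaries}\label{Sec.Pre}

We write $\xi=(\ell_n,\alpha_n)_{n\in\Int}$ and always assume
$0<\ell_-\leq\ell_n\leq\ell_+$ and $|\alpha_n|\leq\alpha_+$.
Energies range over a bounded set. The positive constants $C,c$ may
depend on this set and on the data of the model, but not on~$\xi$,
on the cells considered, or on their number.

\subsection{The straightened tube}

The map $\Psi\mapsto\psi:=\Psi\circ\mathcal{L}_\theta$ is unitary and
takes $H_0^1(\Omega_\theta)$ onto $H_0^1(\Omega_0)$, with uniformly
equivalent norms. It preserves the length of the transverse
gradient~$\nabla'$, and it turns $\partial_1\Psi$ into
$$
  D\psi:=\partial_1\psi-\dot\theta\,\partial_\tau\psi,
  \qquad \partial_\tau:=x_3\partial_2-x_2\partial_3 .
$$
If we also rescale every cell to unit length, then
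$\|\nabla\Psi\|^2-E\|\Psi\|^2$ becomes
\begin{multline}\label{form}
  q_{\xi,E}[\psi]:=\sum_n\int_{(n,n+1)\times\omega}
  \Big(\ell_n^{-1}\big|\partial_1\psi
  -\alpha_n w(x_1-n)\,\partial_\tau\psi\big|^2\\
  +\ell_n|\nabla'\psi|^2-E\,\ell_n|\psi|^2\Big),
\end{multline}
a form on the fixed space $H_0^1(\Omega_0)$. We have
$E\notin\sigma(H)$ if and only if this form induces an isomorphism
$H_0^1\to H^{-1}$. The form is norm-continuous in~$E$ and~$\xi$,
with the supremum norm on sequences. Hence
\begin{equation}\label{open}
  \mbox{the set of pairs $(\xi,E)$ with $E\notin\sigma(H)$ is open.}
\end{equation}
In the original variables, $\ell_n\partial_{\ell_n}q_{\xi,E}[\psi]$ equals
\begin{equation}\label{Dn}
  \mathcal{D}_n[\Psi]:=\|\chi_n\nabla\Psi\|^2-E\|\chi_n\Psi\|^2
  -2\|\chi_n\partial_1\Psi\|^2 .
\end{equation}
We use this notation only for eigenfunctions, with~$E$ the eigenvalue.

\subsection{The bounded tubes}

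For an interval of integers~$\Lambda$, let~$\Omega_\Lambda$ be the open
piece of the tube formed by the cells in~$\Lambda$. Let~$H_\Lambda$ be
its Dirichlet Laplacian and
$G_\Lambda=G_\Lambda(E):=(H_\Lambda-E)^{-1}$.
Up to a rigid motion, these objects depend only on the parameters of the
cells in~$\Lambda$. For $\Lambda=[a,b]$ we put
$$
  X_\Lambda:=\|\chi_aG_\Lambda\chi_b\|.
$$
Dirichlet heat kernels are dominated by the free one. Therefore, for
$\lambda>0$,
\begin{equation}\label{trace}
  \tr\big(\chi_n\one_{(-\infty,\lambda]}(H_\Lambda)\big)
  \leq e\,\tr\big(\chi_ne^{-H_\Lambda/\lambda}\big)
  \leq C\lambda^{3/2}.
\end{equation}
For a real Lipschitz cut-off $\zeta=\zeta(x_1)$ we have the usual identity
\begin{equation}\label{IMS}
  \|\nabla(\zeta\Psi)\|^2
  =\Re(\zeta^2\Psi,-\Delta\Psi)+\|\dot\zeta\,\Psi\|^2 ,
\end{equation}
whenever $\Psi\in H^1$, $\Delta\Psi\in L^2$ and $\zeta\Psi\in H_0^1$.

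By a \emph{solution in}~$\Lambda$ we mean the restriction
to~$\Omega_\Lambda$ of a function $\Psi\in H_0^1(\Omega_\theta)$ such
that $-\Delta\Psi=E\Psi$ in~$\Omega_\Lambda$.

\begin{Lemma}\label{Lem.cut}
Let~$\Psi$ be a solution in $\Lambda=[a,b]$, $a<b$.
\begin{enumerate}
\item
Let~$G$ be either~$G_\Lambda$ or the resolvent at~$E$ of an infinite
tube having the same cells in~$\Lambda$. Then, for $a<n<b$,
$$
  \|\chi_n\Psi\|\leq C\,\|\chi_nG(\chi_a+\chi_b)\|\,
  \|(\chi_a+\chi_b)\Psi\| .
$$
\item
If~$\Psi$ vanishes on the left face of~$\Omega_\Lambda$, then
$\|\chi_a\Psi\|\leq CX_\Lambda\|\chi_b\Psi\|$.
The same holds with the two ends exchanged.
\end{enumerate}
In both statements the resolvent is assumed to exist.
\end{Lemma}
\begin{proof}
Take a smooth~$\zeta$ which vanishes near both faces, equals one on the
inner cells, and varies only in the middle thirds of the cells $a$
and~$b$. Then $\zeta\Psi=-G(2\dot\zeta\partial_1\Psi+\ddot\zeta\Psi)$.
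By~\eqref{IMS}, the norm of $\partial_1\Psi$ on the middle third of a
cell is at most~$C$ times the norm of~$\Psi$ on that cell.
For the second statement omit the cut-off at the left end.
\end{proof}

\section{The Wegner estimate}\label{Sec.Wegner}

In this section $\Lambda$ is finite and $I$ is a compact interval
disjoint from~$\mathcal{T}$. We denote by~$\Pi_j$ the eigenprojection
in $L^2(\omega)$ corresponding to~$E_j$.

\subsection{The stretching inequality}

\begin{Lemma}\label{Lem.stretch}
There are $\beta,c>0$ such that every real eigenfunction~$\Psi$
of~$H_\Lambda$ with eigenvalue $E\in I$ satisfies, for all $m\in\Lambda$,
$$
  \sum_{n\in\Lambda}e^{-\beta|n-m|}\,\mathcal{D}_n[\Psi]
  \leq-c\,\|\chi_m\Psi\|^2 .
$$
\end{Lemma}
\begin{proof}
The constants below do not depend on $\beta\in(0,1]$.
Let $\varrho(x_1)$ be the piecewise linear function with
$\varrho(z_n)=e^{-\beta|n-m|}$. On the $n$-th cell,
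$|\varrho-\varrho(z_n)|+|\dot\varrho|\leq C\beta\varrho$.
Testing the equation with $\varrho\Psi$ gives
$$
  \int\varrho\,\big(|\nabla\Psi|^2-E\Psi^2\big)
  =-\int\dot\varrho\,\Psi\,\partial_1\Psi .
$$
It follows first that $\int\varrho|\nabla\Psi|^2\leq C\int\varrho\Psi^2$,
and then that
\begin{equation}\label{virial}
  \sum_n e^{-\beta|n-m|}\,\mathcal{D}_n[\Psi]
  \leq-2\int\varrho\,|\partial_1\Psi|^2+C\beta\int\varrho\,\Psi^2 .
\end{equation}

To bound the longitudinal energy from below, pass to
$\psi=\Psi\circ\mathcal{L}_\theta$ and put
$\phi:=\sum_j\operatorname{sgn}(E_j-E)\,\Pi_j\psi$.
This function belongs to~$H_0^1$. On almost every cross-section,
$\phi$, $\partial_1\phi$, $\nabla'\phi$ have the same norms as
$\psi$, $\partial_1\psi$, $\nabla'\psi$. Testing the equation
with~$\varrho\phi$, we get
$$
  \sum_j|E_j-E|\int\varrho\,|\Pi_j\psi|^2
  =-\int D(\varrho\phi)\,D\psi
  \leq C\Big(\int\varrho\,\psi^2\Big)^{1/2}
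  \Big(\int\varrho\,|D\psi|^2\Big)^{1/2}.
$$
The left hand side is at least $\dist(I,\mathcal{T})\int\varrho\psi^2$.
Thus $\int\varrho|\partial_1\Psi|^2\geq c\int\varrho\Psi^2$.
Insert this in~\eqref{virial} and take~$\beta$ small.
\end{proof}

\subsection{Removing one cell}

Let $N(\lambda)$ be the number of eigenvalues of~$H_\Lambda$ not
exceeding~$\lambda$. Let $N_n(\lambda)$ be the same number for the
Dirichlet Laplacian on~$\Omega_\Lambda$ with the closure of the $n$-th
cell removed. Note that~$N_n$ does not depend on~$\ell_n$.

\begin{Lemma}\label{Lem.shift}
For~$\lambda$ in a bounded set and $0<\eta\leq c$,
$$
  N_n(\lambda)\leq N(\lambda)\leq N_n(\lambda+C\eta)+C\log^2(1/\eta).
$$
\end{Lemma}
\begin{proof}
The first inequality is domain monotonicity. Put
$\chi:=\chi_{n-1}+\chi_n+\chi_{n+1}$ and
$\Lambda':=\Lambda\cap[n-R,n+R]$. Consider a Brownian path that starts
in the support of~$\chi$ and leaves~$\Omega_{\Lambda'}$ without
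leaving~$\Omega_\Lambda$. Its first coordinate moves by at least
$(R-1)\ell_-$. The Feynman--Kac formula and the Schwarz inequality
therefore give
$$
  \big\|\chi\big(e^{-H_\Lambda}-e^{-H_{\Lambda'}}\oplus0\big)\big\|
  \leq Ce^{-cR^2}\leq\eta
$$
for some $R\leq C\log^{1/2}(1/\eta)$. By~\eqref{trace}, the number~$r$
of eigenvalues of $e^{-H_{\Lambda'}}$ above~$\eta$ is at most
$CR\log^{3/2}(1/\eta)\leq C\log^2(1/\eta)$. Consequently
$\|\chi e^{-H_\Lambda}v\|\leq2\eta\|v\|$ on a subspace of
codimension~$r$.

On $\Ran\one_{(-\infty,\lambda]}(H_\Lambda)$ the operator
$e^{-H_\Lambda}$ has an inverse of norm at most~$e^\lambda$.
So this space contains a subspace of dimension at least $N(\lambda)-r$
on which $\|\chi\Psi\|\leq C\eta\|\Psi\|$.
Let~$\zeta$ vanish on the $n$-th cell, be linear on the two adjacent
cells, and equal one elsewhere. On our subspace
$\|\zeta\Psi\|^2\geq(1-C\eta^2)\|\Psi\|^2$, while~\eqref{IMS} yields
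$$
  \|\nabla(\zeta\Psi)\|^2
  \leq(\Psi,H_\Lambda\Psi)+\|\chi\Psi\|\,\|H_\Lambda\Psi\|
  +C\|\chi\Psi\|^2
  \leq(\lambda+C\eta)\|\Psi\|^2 .
$$
The minimax principle completes the proof.
\end{proof}

\subsection{The local Wegner estimate}

We shall have to condition on certain events. We therefore work under
the following assumption instead of~(H2):
\begin{equation}\label{BV}
  \parbox{0.82\textwidth}{the angles are fixed, and the lengths are
  independent, with densities~$p_n$ supported in $[\ell_-,\ell_+]$
  whose total variations on~$\Real$ are at most~$V$.}
\end{equation}
The constants may depend on~$V$, but not on the angles.
The estimates thus hold under~(H2) as well.

\begin{Theorem}\label{Thm.Wegner}
Assume~\eqref{BV}. There are $\delta_0,C>0$ such that
$$
  \Ex\tr\big(\chi_m\one_{[E-\delta,E+\delta]}(H_\Lambda)\big)
  \leq C\,\delta\log^2(L/\delta)
$$
whenever $E\in I$, $0<\delta\leq\delta_0$, $m\in\Lambda$ and
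$L\geq\max\{|\Lambda|,2\}$.
\end{Theorem}
\begin{proof}
Take~$\delta_0$ small, so that Lemma~\ref{Lem.stretch} applies to the
closed $2\delta_0$-neighbourhood of~$I$. Choose a smooth~$f$ with
$\one_{[E-\delta,E+\delta]}\leq f\leq\one_{[E-2\delta,E+2\delta]}$.
Let~$\Psi_i$ be a real orthonormal eigenbasis of~$H_\Lambda$, with
eigenvalues~$\lambda_i$, and set
$$
  \Phi:=\int f(\lambda)N(\lambda)\,d\lambda
  =\sum_i\int_{\lambda_i}^\infty f(\lambda)\,d\lambda .
$$
The form~\eqref{form} is analytic in~$\ell_n$. By analytic perturbation
theory~\cite[Ch.~VII]{Kato}, $\Phi$ is smooth in~$\ell_n$ and
$$
  \ell_n\partial_{\ell_n}\Phi=-\sum_if(\lambda_i)\,\mathcal{D}_n[\Psi_i].
$$
The right hand side does not depend on the choice of the eigenbasis,
so one basis serves for all~$n$. Lemma~\ref{Lem.stretch} gives
\begin{equation}\label{field}
  \tr\big(\chi_mf(H_\Lambda)\big)
  \leq C\sum_{n\in\Lambda}e^{-\beta|n-m|}\,\ell_n\partial_{\ell_n}\Phi .
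\end{equation}

In the $n$-th term we may replace~$\Phi$ by $\Phi_n:=\int f\,(N-N_n)$.
Apply Lemma~\ref{Lem.shift} with $\eta=\delta/L$.
By~\eqref{trace}, at most~$CL$ eigenvalues contribute to
$\int f(\lambda)[N_n(\lambda+C\eta)-N_n(\lambda)]\,d\lambda$,
and each contributes at most~$C\eta$. Hence
$0\leq\Phi_n\leq C\delta\log^2(L/\delta)$.
The function $\ell\mapsto\ell p_n(\ell)$ has total variation at most~$C$,
so an integration by parts gives
$$
  \Big|\int\ell_n\,p_n(\ell_n)\,\partial_{\ell_n}\Phi_n\,d\ell_n\Big|
  \leq C\delta\log^2(L/\delta).
$$
It remains to take the expectation of~\eqref{field} and sum the
geometric series.
\end{proof}

Summing over~$m$, we get in particular
\begin{equation}\label{Wegner}
  \Prob\big(\dist(E,\sigma(H_\Lambda))\leq\delta\big)
  \leq CL\,\delta\log^2(L/\delta).
\end{equation}
Thus $G_\Lambda(E)$ exists almost surely for each $E\in I$.

\begin{Corollary}\label{Cor.moment}
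Assume~\eqref{BV}. For $E\in I$, $n,m\in\Lambda$ and
$L\geq\max\{|\Lambda|,2\}$,
$$
  \Ex\,\|\chi_nG_\Lambda(E)\chi_m\|^{1/2}\leq C\log^2L .
$$
\end{Corollary}
\begin{proof}
Put $\delta_k:=2^{-k}\delta_0$ and
$Z_k:=\delta_k^{-1}
\tr\big((\chi_n+\chi_m)\one_{[E-\delta_k,E+\delta_k]}(H_\Lambda)\big)$.
The eigenfunction expansion gives
$\|\chi_nG_\Lambda\chi_m\|\leq\delta_0^{-1}+\sum_{k\geq0}Z_k$.
By the Schwarz inequality, Theorem~\ref{Thm.Wegner} and~\eqref{Wegner},
\begin{align*}
  \Ex Z_k^{1/2}
  &\leq(\Ex Z_k)^{1/2}\,\Prob(Z_k\neq0)^{1/2}\\
  &\leq C(k+\log L)\min\big\{1,\ L^{1/2}2^{-k/2}(k+\log L)\big\}.
\end{align*}
The terms with $k\leq3\log_2L$ add up to at most $C\log^2L$,
and the others to at most~$C$.
\end{proof}

\subsection{The absence of fixed eigenvalues}

The following fact holds at the thresholds too.

\begin{Proposition}\label{Prop.fixed}
Assume \textup{(H2)}. A given $E\in\Real$ is almost surely not an
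eigenvalue of~$H$.
\end{Proposition}
\begin{proof}
Fix~$n$ and all parameters except $\ell=\ell_n$, and write~$q_\ell$ for
the form~\eqref{form}. Let~$\mathcal{Z}$ be the set of pairs
$(\ell,\psi)$ with real $\psi\in H_0^1(\Omega_0)$ and
$q_\ell(\cdot,\psi)=0$. Any two such pairs satisfy
$(q_{\ell'}-q_\ell)(\psi',\psi)=0$. If $(\ell,\psi)$ is a limit of
pairs with $\ell'\neq\ell$, division by $\ell'-\ell$ shows that
$\partial_\ell q_\ell[\psi]=0$. So~$\ell$ is locally constant on the
part of~$\mathcal{Z}$ where $\partial_\ell q_\ell[\psi]\neq0$.
By separability it takes only countably many values there.

The event that some real $\Psi\in\ker(H-E)$ has
$\mathcal{D}_n[\Psi]\neq0$ is the projection of a Borel set, hence
measurable. By Fubini's theorem it has probability zero.
Almost surely, then, $\mathcal{D}_n[\Psi]=0$ for all~$n$ and all
such~$\Psi$. Summing~\eqref{Dn} over~$n$ gives $\partial_1\Psi=0$.
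Since the extension of~$\Psi$ by zero lies in $H^1(\Real^3)$,
it vanishes.
\end{proof}

\section{The spectral gaps}\label{Sec.gap}

This section is deterministic. Its purpose is the following result.

\begin{Theorem}\label{Thm.gap}
Assume \textup{(H1)}. Let $E\notin\mathcal{T}$, let
$\mathcal{I}\subset(0,\infty)$ be a non-empty open interval, and let
$\eps_0>0$. There is a periodic sequence~$\xi$, with
$\ell_n\in\mathcal{I}$ and $|\alpha_n|\leq\eps_0$ for all~$n$, such that
$E\notin\sigma(H)$.
\end{Theorem}

For $E<E_1$ the straight tube will do, so let $E_J<E<E_{J+1}$.
The modes $j\leq J$ are called \emph{open} and the others
\emph{closed}. We put $k_j:=|E-E_j|^{1/2}$; note that
$k_1>\dots>k_J>0$. We work in~$\Omega_0$, without rescaling the cells,
and write~$x$ and~$\partial$ for~$x_1$ and~$\partial_1$.
Inner products are antilinear in the first argument.

\subsection{Scattering by one cell}

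Let~$\mathcal{B}$ be the Banach space of functions which are locally
in $H_0^1(\Omega_0)$ with respect to~$x$ and satisfy
$\sup_y\|\psi\|_{H^1((y,y+1)\times\omega)}<\infty$.
Let $\mathcal{A}_j:=\Ran\Pi_j\oplus\Ran\Pi_j$, with elements
$(a_j^+,a_j^-)$, and $\mathcal{A}:=\bigoplus_{j\leq J}\mathcal{A}_j$.
The solutions in~$\mathcal{B}$ of the untwisted equation at energy~$E$
are exactly
$$
  \psi_a:=\sum_{j\leq J}k_j^{-1/2}
  \big(e^{ik_jx}a_j^++e^{-ik_jx}a_j^-\big),
  \qquad a\in\mathcal{A}.
$$
Let~$\Sigma$ and~$R_s$ multiply~$a_j^\pm$ by~$\pm1$ and by
$e^{\pm ik_js}$, respectively. Then $\psi_a(\cdot+s)=\psi_{R_sa}$.

Now twist a single cell $(0,\ell)$ by a small angle~$\eps$. That is,
$\dot\theta=\eps b$, where $b(x):=\ell^{-1}w(x/\ell)$ on $(0,\ell)$ and
$b:=0$ elsewhere. The form is perturbed by
$W_\eps=\eps W^{(1)}+\eps^2W^{(2)}$, where
$$
  \langle\phi,W^{(1)}\psi\rangle
  :=-(\partial\phi,b\,\partial_\tau\psi)-(b\,\partial_\tau\phi,\partial\psi),
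  \qquad
  \langle\phi,W^{(2)}\psi\rangle
  :=(b\,\partial_\tau\phi,b\,\partial_\tau\psi).
$$
We invert the untwisted operator by
$\mathcal{G}:=\sum_m g_m*\Pi_m$, with the real even kernels
$$
  g_m(x):=-\frac{\sin k_m|x|}{2k_m}\quad(m\leq J),
  \qquad
  g_m(x):=\frac{e^{-k_m|x|}}{2k_m}\quad(m>J).
$$
They satisfy $(-\partial^2+E_m-E)g_m=\delta$. On the closed modes
$\mathcal{G}$ is the inverse of a coercive operator $H_0^1\to H^{-1}$.
There are finitely many open modes, and $W^{(1)}\psi$, $W^{(2)}\psi$
are supported in $0\leq x\leq\ell$. Hence $\mathcal{G}W^{(1)}$ and
$\mathcal{G}W^{(2)}$ are bounded on~$\mathcal{B}$.

A function $\psi\in\mathcal{B}$ solves the twisted equation if and only
if $\psi+\mathcal{G}W_\eps\psi=\psi_a$ for some $a\in\mathcal{A}$.
For small~$\eps$ each~$a$ determines exactly one~$\psi$. Define
$K_\eps$ on~$\mathcal{A}$ by
$(a',K_\eps a):=\langle\psi_{a'},W_\eps\psi\rangle$. The Neumann series
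gives $K_\eps=\eps K^{(1)}+\eps^2K^{(2)}+O(\eps^3)$, where
$K^{(1)}$ and~$K^{(2)}$ are Hermitian and
\begin{equation}\label{K2}
  (a',K^{(2)}a)=\big\langle\psi_{a'},
  (W^{(2)}-W^{(1)}\mathcal{G}W^{(1)})\psi_a\big\rangle .
\end{equation}
By the formula for~$g_j$, the open part of~$\psi$ equals $\psi_{a^L}$
for $x<0$ and $\psi_{a^R}$ for $x>\ell$, where
$$
  a^L=\big(1-\tfrac{1}{4i}\Sigma K_\eps\big)a,
  \qquad
  a^R=\big(1+\tfrac{1}{4i}\Sigma K_\eps\big)a .
$$
For small~$\eps$, therefore, \emph{a solution in~$\mathcal{B}$ is
determined by~$a^L$}, and $a^R=S_\eps a^L$ with
$S_\eps:=(1+\frac1{4i}\Sigma K_\eps)(1-\frac1{4i}\Sigma K_\eps)^{-1}$.
In the product of two opposite twists, $K^{(1)}$ cancels to second order:
\begin{equation}\label{pair}
  S_\eps S_{-\eps}=1+\eps^2B+O(\eps^3),
  \qquad B:=-i\,\Sigma K^{(2)} .
\end{equation}

\subsection{The reflection of a mode into itself}

This is the only place where (H1) is used.

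\begin{Lemma}\label{Lem.reflect}
For all $\ell>0$ outside a countable set, and all $j\leq J$, the block
of~$K^{(2)}$ that maps~$a_j^+$ to the component~$a_j^-$ is invertible.
\end{Lemma}
\begin{proof}
Write $k=k_j$ and $f:=be^{ikx}$, and let $v,v'\in\Ran\Pi_j$.
Up to the factor~$k^{-1}$, the block is the form
$$
  \rho(v',v):=\big\langle e^{-ikx}v',
  (W^{(2)}-W^{(1)}\mathcal{G}W^{(1)})\,e^{ikx}v\big\rangle .
$$
Put $t_m(v',v):=(\Pi_m\partial_\tau v',\Pi_m\partial_\tau v)$.
The contribution of~$W^{(2)}$ is $\sum_mt_m\int f^2$.
Since~$\partial_\tau$ is antisymmetric on $H_0^1(\omega)$,
$$
  W^{(1)}(e^{ikx}v)=[(\partial+ik)f]\,\partial_\tau v,
  \qquad
  W^{(1)}(e^{-ikx}v')=\overline{(\partial+ik)f}\;\partial_\tau v'
$$
in the sense of distributions. The term to be subtracted is therefore
$$
  \sum_mt_m\int f\,(-\partial^2-k^2)(g_m*f)
  =\sum_mt_m\Big(\int f^2-(E_m-E_j)\int f\,(g_m*f)\Big).
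$$
We arrive at
\begin{equation}\label{rho}
  \rho(v',v)=\sum_m(E_m-E_j)\,t_m(v',v)\,\gamma_m(\ell),
\end{equation}
where
$$
  \gamma_m(\ell):=\int_0^1\!\!\int_0^1w(s)w(s')\,
  e^{ik\ell(s+s')}\,g_m(\ell|s-s'|)\,ds\,ds' .
$$
Each~$\gamma_m$ extends holomorphically to $\Re\ell>0$, and
$|\gamma_m|\leq Ck_m^{-2}$ locally uniformly there.
As $\sum_m|t_m|<\infty$, the determinant of~$\rho$ is holomorphic
in~$\ell$. It suffices to show that it is non-zero for small $\ell>0$.

We claim that, for $v\neq0$, some closed mode has $t_m(v,v)>0$.
Otherwise $\partial_\tau v$ is a finite sum of Dirichlet eigenfunctions.
These are smooth up to the arc of~(H1), so both~$v$ and
$\partial_\tau v$ vanish on it. The vector field~$\partial_\tau$ is
transversal to a subarc, and on this subarc $v=0$ and $\nabla'v=0$.
The extension of~$v$ by zero then solves the Helmholtz equation across
the subarc. By analyticity $v=0$, which proves the claim.

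Since $\Ran\Pi_j$ has finite dimension, the sum of~$t_m$ over a suitable
finite set of closed modes is positive definite.
If $2k\ell\leq1$, then $\Re\gamma_m(\ell)\geq0$ for every closed mode,
and these modes have $E_m>E_j$. As $\ell\to0$, $\gamma_m(\ell)$ tends
to~$g_m(0)$, which is positive for closed modes and zero for open ones.
Hence~\eqref{rho} gives $\Re\rho(v,v)\geq c\|v\|^2$ for small~$\ell$.
\end{proof}

\begin{Remark}
For the Hardy inequality it is enough that~$\omega$ is not rotationally
symmetric~\cite{KZ}. This is not enough for Theorem~\ref{Thm.main}.
Let~$v$ be the second radial eigenfunction of a centred disc, and remove
from the disc a proper closed arc of the nodal circle of~$v$.
For the resulting cross-section, $L^2(\Real)\otimes v$ reduces~$H$ for
every~$\theta$ and carries absolutely continuous spectrum.
\end{Remark}

\subsection{A hyperbolic product}

Fix $\ell\in\mathcal{I}$ outside the exceptional set of
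Lemma~\ref{Lem.reflect}. Decrease~$\eps_0$ so that the construction
of~$S_\eps$ applies for $|\eps|\leq\eps_0$.

\begin{Lemma}\label{Lem.word}
There are $s_i\in\Real$ and $\eps_i\in[-\eps_0,\eps_0]$ such that
$$
  \mathcal{M}:=R_{s_P}S_{\eps_P}\cdots R_{s_1}S_{\eps_1}
$$
has no eigenvalue on the unit circle.
\end{Lemma}
\begin{proof}
Let~$\mathfrak{S}$ be the closure of the set of all such products.
It is a semigroup. Put
$$
  \mathfrak{W}:=\{A \ |\ e^{tA}\in\mathfrak{S}\mbox{ for all }t\geq0\}.
$$
By the Lie product formula, $\mathfrak{W}$ is a closed convex cone.
It is invariant under conjugation by~$R_s$. It contains~$B$, as one sees
by raising~\eqref{pair} to the $n$-th power with $\eps^2=t/n$.

Write $R_sBR_{-s}=\sum_\mu e^{i\mu s}B_\mu$, a finite sum.
Averaging over $s\in\Real$ shows that $B_0\in\mathfrak{W}$.
The numbers~$\pm k_j$ are distinct, so~$B_0$ consists of the diagonal
blocks of~$B$ and is skew-Hermitian. The closure of
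$\{e^{tB_0}\}_{t\geq0}$ is thus a compact group, and
$-B_0\in\mathfrak{W}$ as well. Averaging with the non-negative weight
$2+2\cos2k_js$ and adding~$-2B_0$, we conclude that
$$
  A_j:=B_{2k_j}+B_{-2k_j}\in\mathfrak{W}.
$$

Let $\mathcal{A}_{\geq j}:=\bigoplus_{i\geq j}\mathcal{A}_i$.
For open modes $i,i'\geq j$, the equality $|k_i\pm k_{i'}|=2k_j$ forces
$i=i'=j$. So the compression of~$A_j$ to $\mathcal{A}_{\geq j}$ consists
only of the two blocks of~$B$ that exchange $a_j^+$ and~$a_j^-$.
These blocks are adjoint to each other, and they are invertible by
Lemma~\ref{Lem.reflect}. The compression is therefore Hermitian, with
kernel $\mathcal{A}_{\geq j+1}$.

By downward induction we find $Q_j\in\mathfrak{W}$ whose compression to
$\mathcal{A}_{\geq j}$ has no eigenvalue on the imaginary axis.
Take $Q_J:=A_J$ and $Q_j:=A_j+tQ_{j+1}$ with a small $t>0$.
Indeed, as $t\to0$, each eigenvalue of the compression of~$Q_j$ either
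tends to a non-zero real number or equals $t\mu+o(t)$, where~$\mu$ is an
eigenvalue of the compression of~$Q_{j+1}$ to $\mathcal{A}_{\geq j+1}$.
This is first-order perturbation theory for a semisimple
eigenvalue~\cite[Sec.~II.2.3]{Kato}.

The matrix $e^{Q_1}\in\mathfrak{S}$ has no eigenvalue on the unit
circle. The same is true of every product close enough to it.
\end{proof}

\subsection{The periodic twist -- Proof of Theorem~\ref{Thm.gap}}

It remains to control the closed modes, which we do by moving the twists
far apart. Extend $s_i,\eps_i$ to $i\in\Int$ with period~$P$.
Since $s\mapsto R_s$ is almost periodic, there are numbers $d_i^\nu$,
$P$-periodic in~$i$, such that
\begin{equation}\label{distances}
  d_i^\nu\to\infty
  \quad\mbox{and}\quad
  R_{d_i^\nu}\to R_{s_i}
  \qquad\mbox{as }\nu\to\infty .
\end{equation}
Place cells with parameters $(\ell,\eps_i)$ on the intervals
$(y_i,y_i+\ell)$, where $y_{i+1}-y_i=d_i^\nu$. Every large number is a
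sum of elements of~$\mathcal{I}$, so the spaces in between can be filled
periodically with untwisted cells. We claim that~$E$ is not in the
spectrum of this tube if~$\nu$ is large.

Suppose the contrary along a subsequence. By Floquet theory there are
non-zero solutions~$\psi^\nu$ that are multiplied by a number
$e^{i\vartheta_\nu}$ of modulus one under a shift by the period.
On a straight piece each mode solves an ordinary differential equation,
so we may normalize by
\begin{equation}\label{normal}
  \sum_{i=1}^P
  \|\psi^\nu\|^2_{H^1((y_i-1,\,y_i+\ell+1)\times\omega)}=1 .
\end{equation}
On each straight piece the open part of~$\psi^\nu$ is some~$\psi_a$,
and $|a|\leq C$ by~\eqref{normal}. The closed part satisfies a coercive
equation there. By~\eqref{IMS}, with a cut-off that varies within unit
distance of the ends, its $H^1$~norm on the whole piece is at most~$C$.
Thus~$\psi^\nu$ is bounded in~$\mathcal{B}$.

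Along a further subsequence, $e^{i\vartheta_\nu}\to e^{i\vartheta}$ and
$\psi^\nu(\cdot+y_i)\to\phi_i\in\mathcal{B}$ for each~$i$.
On bounded pieces the convergence holds in~$L^2$ by Rellich's theorem,
and then in~$H^1$ by~\eqref{IMS}. The limit~$\phi_i$ solves the one-cell
problem with the angle~$\eps_i$. By~\eqref{distances}, the amplitudes of
these limits satisfy
$$
  a_{i+1}^L=R_{s_i}a_i^R=R_{s_i}S_{\eps_i}a_i^L,
  \qquad a_{P+1}^L=e^{i\vartheta}a_1^L .
$$
So $\mathcal{M}a_1^L=e^{i\vartheta}a_1^L$, and Lemma~\ref{Lem.word}
forces $a_1^L=0$. Then all~$a_i^L$ vanish, and hence all~$\phi_i$ vanish.
This contradicts~\eqref{normal}. \qed

\section{The localization}\label{Sec.loc}

Assume (H1) and (H2), and fix $E_*\notin\mathcal{T}$.
The support of a density of bounded variation contains an interval.
By Theorem~\ref{Thm.gap} there is thus a periodic sequence
$\xi^*=(\ell_n^*,\alpha_n^*)$, with entries in the supports of our
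distributions, whose spectrum does not contain~$E_*$.
Call the $n$-th cell \emph{tuned} if
$$
  |\ell_n-\ell_n^*|\leq\eta
  \qquad\mbox{and}\qquad
  |\alpha_n-\alpha_n^*|\leq\eta .
$$
By~\eqref{open} we can fix $\eta>0$ so that $[E_*-2\eta,E_*+2\eta]$
contains no threshold and no spectrum of any tube whose cells are all
tuned. Put
$$
  I:=[E_*-\eta,E_*+\eta],\qquad I_*:=(E_*-\eta/2,E_*+\eta/2).
$$
Cells are tuned independently, each with probability at least some
$p_*\in(0,1)$. From now on the constants may depend on~$\xi^*$
and~$\eta$. All estimates are uniform in $E\in I$.

If all cells are tuned, then $\dist(E,\sigma(H))\geq\eta$, and the
Combes--Thomas estimate~\cite{CT} gives
$\|\chi_n(H-E)^{-1}\chi_m\|\leq Ce^{-c|n-m|}$.
(Conjugation by $e^{ax_1}$ adds to~$H$ the term $2a\partial_1-a^2$,
which is relatively small for small~$a$.) A tuned block can be completed
by~$\xi^*$ to such a tube. By Lemma~\ref{Lem.cut}, every solution in a
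tuned block $[n-r,n+r]$ therefore satisfies
\begin{equation}\label{barrier}
  \|\chi_n\Psi\|\leq Ce^{-cr}
  \big(\|\chi_{n-r}\Psi\|+\|\chi_{n+r}\Psi\|\big).
\end{equation}

\subsection{The initial scale}

Write $X_L:=X_{[1,L]}$.

\begin{Lemma}\label{Lem.initial}
There is $c_0>0$ such that $\Ex X_L^{1/4}\leq L^{-c_0}$ for all
large~$L$.
\end{Lemma}
\begin{proof}
Let~$\mathcal{F}$ be the $\sigma$-algebra generated by all the angles
and all the events $\{|\ell_n-\ell_n^*|\leq\eta\}$.
Given~$\mathcal{F}$, the lengths are independent. Their densities are
normalized restrictions of the original density to an interval or to its
complement. Since~$\xi^*$ is periodic, only finitely many such densities
occur. Hence~\eqref{BV} holds conditionally on~$\mathcal{F}$, with a
deterministic~$V$, and Corollary~\ref{Cor.moment} applies to conditional
expectations.

Put $r:=\lfloor\log L/(5\log(1/p_*))\rfloor$. The interval $[2,L-1]$
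contains at least $cL/\log L$ disjoint blocks of $2r+1$ cells.
Each is tuned with probability at least $p_*L^{-2/5}$.
So, except on an event of probability at most $e^{-\sqrt L}$, one of
them is tuned. Let $[n-r,n+r]$ be the first tuned block.
Both~$n$ and the exceptional event are $\mathcal{F}$-measurable.

Apply the second part of Lemma~\ref{Lem.cut} on $[1,n]$, and
then~\eqref{barrier}, to the functions $\Psi=G_{[1,L]}\chi_Lv$.
This yields
$$
  X_L\leq Ce^{-cr}\,X_{[1,n]}
  \sum_\pm\|\chi_{n\pm r}G_{[1,L]}\chi_L\| .
$$
By the Schwarz inequality and Corollary~\ref{Cor.moment},
$\Ex(X_L^{1/4}\,|\,\mathcal{F})\leq Ce^{-cr/4}\log^2L$ outside the
exceptional event. On that event the corollary gives the bound
$C\log L$. Since~$r$ is of order $\log L$, the lemma follows.
\end{proof}

\subsection{The exponential decay}

\begin{Proposition}\label{Prop.decay}
There is $\gamma_0>0$ such that, for all large~$L$,
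$$
  \Prob\big(X_L>e^{-\gamma_0L}\big)\leq e^{-L^{2/3}} .
$$
\end{Proposition}
\begin{proof}
Split $\Lambda=[a,b]$ into $\Lambda'=[a,n]$ and $\Lambda''=[n+1,b]$.
Two applications of the second part of Lemma~\ref{Lem.cut}, together
with the self-adjointness of~$G_\Lambda$, give
$$
  X_\Lambda\leq CX_{\Lambda'}\|\chi_nG_\Lambda\chi_b\|
  \leq CX_{\Lambda'}X_{\Lambda''}\|\chi_nG_\Lambda\chi_{n+1}\| .
$$
For $p>0$ write $|X|_p:=(\Ex X^p)^{1/p}$. The variables $X_{\Lambda'}$
and $X_{\Lambda''}$ are independent. By the H\"older inequality and
Corollary~\ref{Cor.moment},
$$
  |X_\Lambda|_{p'}\leq C\,(\log|\Lambda|)^4\,
  |X_{\Lambda'}|_p\,|X_{\Lambda''}|_p,
  \qquad \frac1{p'}=\frac1p+2 .
$$
For a large integer~$L_0$, let~$u_k$ be the maximum of
$|X_L|_{1/(2k+4)}$ over $2^kL_0\leq L\leq2^{k+1}L_0$. Splitting
intervals in the middle, we get
$u_{k+1}\leq C\log^4(2^{k+2}L_0)\,u_k^2$.
Lemma~\ref{Lem.initial} gives $u_0\leq L_0^{-4c_0}$. Consequently
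\begin{align*}
  2^{-k}\log u_k
  &\leq\log u_0+\sum_{i\geq0}2^{-i-1}\log\big(C\log^4(2^{i+2}L_0)\big)\\
  &\leq-4c_0\log L_0+C\log\log L_0 .
\end{align*}
Fix~$L_0$ so large that the right hand side is at most~$-1$, and put
$\gamma_0:=1/(4L_0)$. For $2^kL_0\leq L\leq2^{k+1}L_0$ we have
$\gamma_0L\leq2^{k-1}$, and the Markov inequality yields
$$
  \Prob\big(X_L>e^{-\gamma_0L}\big)
  \leq\exp\Big(-\frac{2^{k-1}}{2k+4}\Big)\leq e^{-cL/\log L}.
$$
This is at most $e^{-L^{2/3}}$ for large~$L$.
\end{proof}

\subsection{From one energy to all energies}

For $\Lambda=\Lambda_L(n):=[n-L,n+L]$ put
$$
  Y_\Lambda(E):=\|\chi_nG_\Lambda(E)(\chi_{n-L}+\chi_{n+L})\|,
$$
with the value~$+\infty$ if $E\in\sigma(H_\Lambda)$.

\begin{Proposition}\label{Prop.two}
There is $\gamma_1>0$ with the following property. If~$L$ is large and
$\Lambda_L(n)\cap\Lambda_L(m)=\emptyset$, then, with probability at
least $1-e^{-\sqrt L/5}$,
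\begin{equation}\label{two}
  \min\big\{Y_{\Lambda_L(n)}(E),\,Y_{\Lambda_L(m)}(E)\big\}
  \leq e^{-\gamma_1L}
  \qquad\mbox{for all }E\in I_* .
\end{equation}
\end{Proposition}
\begin{proof}
Let $\Lambda=\Lambda_L(n)$ and $\delta:=e^{-\sqrt L/4}$.
By Lemma~\ref{Lem.cut},
$$
  \|\chi_{n-L}G_\Lambda\chi_n\|
  \leq CX_{[n-L,n-1]}\,\|\chi_{n-1}G_\Lambda\chi_n\| ,
$$
and similarly at the other end. Proposition~\ref{Prop.decay} and
Corollary~\ref{Cor.moment} then show that each $E\in I$ belongs to the
random set
$$
  \mathcal{E}:=\{E\in I\ |\ Y_\Lambda(E)>e^{-\gamma_0L/2}\}
$$
with probability at most~$\delta^4$. By Fubini's theorem and the Markov
inequality, the Lebesgue measure of~$\mathcal{E}$ is at most~$\delta^2$,
except with probability~$C\delta^2$.

Suppose that $|\mathcal{E}|\leq\delta^2$, and let $E\in I_*$ satisfy
$\dist(E,\sigma(H_\Lambda))\geq\delta$. Put $M:=\lceil\sqrt L\rceil$.
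The set of $h>0$ such that one of the points $E+h,\dots,E+Mh$ lies
in~$\mathcal{E}$ has measure at most~$M\delta^2$. Choose
$h\in(0,2M\delta^2]$ outside this set. For large~$L$ all these points
lie in~$I$ and within $\delta/2$ of~$E$. Iterating the resolvent
identity, we have
$$
  \sum_{j=0}^M(-1)^{M-j}\binom{M}{j}G_\Lambda(E+jh)
  =M!\,h^M\prod_{j=0}^MG_\Lambda(E+jh).
$$
Solving for the term $j=0$ gives
$$
  Y_\Lambda(E)\leq2^Me^{-\gamma_0L/2}+\frac2\delta\,(4M^2\delta)^M
  \leq e^{-\gamma_1L},
  \qquad\gamma_1:=\min\{\gamma_0/3,1/5\}.
$$

The same argument applies to $\Lambda_L(m)$. Apart from the two
exceptional events, \eqref{two} can thus fail only if $H_{\Lambda_L(m)}$
has an eigenvalue within~$2\delta$ of one of the at most~$CL$
eigenvalues of $H_{\Lambda_L(n)}$ in~$I$. The two spectra are
independent. By~\eqref{Wegner} this event has probability at most
$CL^2\delta\log^2(L/\delta)\leq CL^3\delta$.
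\end{proof}

\subsection{The twisted tubes -- Proof of Theorem~\ref{Thm.main}}

\noindent\emph{1.~The dynamical bound.}
Let $|n-m|$ be large, put $L:=\lfloor|n-m|/3\rfloor$, and suppose
that~\eqref{two} holds. Let~$\Lambda$ be any finite interval containing
both $\Lambda_L(n)$ and $\Lambda_L(m)$. Let~$\Psi_i$ be an orthonormal
eigenbasis of $\Ran\one_{I_*}(H_\Lambda)$. By Lemma~\ref{Lem.cut},
each~$\Psi_i$ satisfies
\begin{equation}\label{either}
  \|\chi_k\Psi_i\|\leq Ce^{-\gamma_1L}\,
  \|(\chi_{k-L}+\chi_{k+L})\Psi_i\|
  \qquad\mbox{for $k=n$ or for $k=m$.}
\end{equation}
The Schwarz inequality and~\eqref{trace} give
$\sum_i\|\chi_n\Psi_i\|\,\|\chi_m\Psi_i\|\leq Ce^{-\gamma_1L}$. Hence
$$
  \|\chi_nf(H_\Lambda)\chi_m\|\leq Ce^{-\gamma_1L}
  \qquad\mbox{whenever}\qquad|f|\leq\one_{I_*}.
$$
For continuous~$f$, monotone convergence of the forms gives
$f(H_\Lambda)\oplus0\to f(H)$ strongly as $\Lambda\uparrow\Int$,
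so the bound holds for~$H$. It is preserved under pointwise limits
of~$f$, and so it extends to all Borel functions with
$|f|\leq\one_{I_*}$. A compact interval without thresholds is covered by
finitely many intervals~$I_*$. Now~\eqref{dynamical} follows from
Proposition~\ref{Prop.two}.

\smallskip\noindent\emph{2.~The pure point spectrum.}
Cover $\Real\setminus\mathcal{T}$ by countably many intervals~$I_*$.
By the Borel--Cantelli lemma, almost surely the following holds:
for each of these intervals and each~$m$, \eqref{two} is true with
$L=\lfloor|n-m|/3\rfloor$ for all but finitely many~$n$.
By the first step,
$$
  \lim_{R\to\infty}\ \sup_{t\in\Real}\ \sum_{|n|>R}
  \big\|\chi_ne^{-itH}\one_{I_*}(H)\chi_m\big\|=0 .
$$
The operators $\chi_n(H+1)^{-1}$ are compact. By the RAGE theorem,
the range of $\one_{I_*}(H)\chi_m$ therefore lies in the pure point
subspace, for every~$m$. The countable set~$\mathcal{T}$ cannot carry
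a continuous measure, so the spectrum is pure point.

\smallskip\noindent\emph{3.~The eigenfunctions.}
By Proposition~\ref{Prop.fixed}, almost surely no threshold is an
eigenvalue. Every normalized eigenfunction~$\Psi$ then has its
eigenvalue in some~$I_*$. Choose~$m$ with $\chi_m\Psi\neq0$.
For all large~$|n|$, the function~$\Psi$ satisfies~\eqref{either}.
The case $k=m$ is impossible for large~$L$. Hence
$\|\chi_n\Psi\|\leq Ce^{-\gamma_1|n-m|/3}$.

\smallskip\noindent\emph{4.~The spectrum as a set.}
The Poincar\'e inequality in the cross-section gives $H\geq E_1$.
Almost surely there are arbitrarily long runs of cells with arbitrarily
small angles. Let $k\in\Real$ and $0\neq v\in\Ran\Pi_1$. Cutting off
$e^{ikx_1}v$ slowly inside such runs, we get normalized functions
on~$\Omega_0$ whose images under the straightened operator
$H-E_1-k^2$ tend to zero in~$H^{-1}$. Thus $E_1+k^2\in\sigma(H)$. \qed

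\subsection{The continuum strips -- Proof of Theorem~\ref{Thm.Anderson}}

Now all cells are straight and have unit length. Put
$u_n:=u(x_1-n,x')$. The potential is uniformly bounded, so
\eqref{open}, Lemma~\ref{Lem.cut} and Lemma~\ref{Lem.shift} hold with
the same proofs. The right hand side of~\eqref{trace} becomes
$C(1+|\lambda|)^{d/2}$, and the power of the logarithm in
Lemma~\ref{Lem.shift} becomes $(d+1)/2$. The value of this power played
no role above. Two ingredients have to be replaced.

\smallskip\noindent\emph{1.~The Wegner estimate.}
Eigenfunctions of~$H_\Lambda$ with eigenvalues in a bounded set satisfy
$$
  \|\chi_n\Psi\|^2\leq C\int u_n|\Psi|^2
  +\frac1{10}\sum_{|i-n|\leq1}\|\chi_i\Psi\|^2 .
$$
Indeed, otherwise there is a sequence, translated so that $n=0$, with
$\|\chi_0\Psi\|=1$, bounded norms on the adjacent cells, and
$\int u|\Psi|^2\to0$. By the analogue of~\eqref{IMS} and Rellich's
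theorem, a subsequence converges on the cell to a non-zero solution of
$-\Delta\Psi+\alpha u\Psi=E\Psi$ that vanishes on an open set.
This contradicts unique continuation. Summing with the weights
$2^{-|n-m|}$ and absorbing the last term, we get
$$
  \|\chi_m\Psi\|^2\leq C\sum_n2^{-|n-m|}\int u_n|\Psi|^2 .
$$
The integral is the derivative of the form with respect to~$\alpha_n$.
This inequality thus takes the place of Lemma~\ref{Lem.stretch}.
With $-\partial_{\alpha_n}$ instead of $\ell_n\partial_{\ell_n}$, we
obtain Theorem~\ref{Thm.Wegner} and Corollary~\ref{Cor.moment}, up to
the powers of the logarithms, for independent~$\alpha_n$ whose densities
have uniformly bounded variation. The proof of
Proposition~\ref{Prop.fixed} now gives $\int u_n|\Psi|^2=0$, and again
$\Psi=0$ by unique continuation.

\smallskip\noindent\emph{2.~The gaps.}
For $E<E_1$ take the zero potential. For $E_J<E<E_{J+1}$ repeat
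Section~\ref{Sec.gap} with $W_\eps=\eps u$ and $0\leq\eps\leq\eps_0$.
Since $S_\eps=1-\frac{i\eps}2\Sigma K^{(1)}+O(\eps^2)$, the
cone~$\mathfrak{W}$ contains $B:=-i\Sigma K^{(1)}$. The block considered
in Lemma~\ref{Lem.reflect} is now given by the form
$$
  \rho(v',v)=\int e^{2ik_jx_1}\,u\,\overline{v'}\,v
  \qquad\mbox{on}\qquad\Ran\Pi_j .
$$
It is entire in~$k_j$ and positive definite at $k_j=0$. So it is
invertible for all but countably many~$E$, and for these energies
Lemma~\ref{Lem.word} holds with the same proof.

The distances in~\eqref{distances} must now be integers. By Kronecker's
theorem this can be arranged if $\pi,k_1,\dots,k_J$ are rationally
independent. That excludes only countably many further energies.
Indeed, a non-trivial integer combination of the functions
$\sqrt{E-E_j}$ is analytic, and it is non-constant because of its
singularity at the largest threshold involved.

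\smallskip\noindent\emph{3.~Conclusion.}
For every~$E_*$ outside a countable set we have found a periodic
sequence~$\alpha_n^*$, with values in the support of the distribution,
whose spectrum misses~$E_*$. Call a cell tuned if
$|\alpha_n-\alpha_n^*|\leq\eta$, and let~$\mathcal{F}$ be generated by
these events alone. Lemma~\ref{Lem.initial} and
Propositions~\ref{Prop.decay} and~\ref{Prop.two} follow as before.
So do the first three steps of the proof of Theorem~\ref{Thm.main},
with the countable exceptional set in place of~$\mathcal{T}$. \qed

\section{Conclusions}\label{Sec.end}

A single twist repels a particle of low energy, and this is the origin
of the Hardy inequality and of the faster cooling found in~\cite{KZ}.
Formula~\eqref{rho} shows what remains of the repulsion at higher
energies. Through its coupling to the closed modes, a twist reflects a
part of every propagating mode. When twists are repeated at random,
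these weak reflections suppress the transport altogether.

The argument of Section~\ref{Sec.loc} used only a local Wegner estimate
and one periodic configuration with a gap at the given energy.
We expect it to apply to other waveguides, such as randomly bent ones.

Several questions remain open. Our bound on the localization length is
not quantitative, and it would be interesting to find its true order for
weak twisting and for high energies. We do not know
whether~\eqref{dynamical} holds on intervals that contain a threshold.
Finally, the proof needs random lengths in Section~\ref{Sec.Wegner} and
angles near zero in Section~\ref{Sec.gap}. In particular, it does not
cover the model of~\cite{KKR}, in which the twists are equally spaced.
We believe that neither restriction is necessary.

\begin{Conjecture}
Assume \textup{(H1)}, let $\ell_n=1$ for all~$n$, and let the
angles~$\alpha_n$ be independent, identically distributed, bounded and
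non-constant. Then~$H$ has pure point spectrum almost surely.
\end{Conjecture}

\end{document}
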